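\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathfrak G}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ndeg}{\overline{deg}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Rational curves and the geometric Lang conjecture\\ for very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\subset\PP^n$ be a very general hypersurface of degree $d\ge n+3$, or of degree $d=n+2$ with $n\ge1000$. We prove that every rational curve on $X$ is a rational normal curve of degree at most $(n-4)/(d-n-1)$, and that $X$ contains no curve of geometric genus one. Every subvariety not contained in the union of the rational curves is of general type, and $X$ is algebraically hyperbolic outside this union. Thus Voisin's boundedness conjecture and the geometric Lang conjecture hold for very general hypersurfaces of general type, for all but finitely many pairs $(n,d)$.
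\end{abstract}

\section{Introduction}

Let $X\subset\PP^n$, $n\ge3$, be a very general complex hypersurface of degree $d\ge n+2$. Put $\kappa=d-n-1$, so that $K_X=\OO_X(\kappa)$. Let $R_m(X)$ be the space of integral rational curves of degree $m$ on $X$. We address three conjectures.
\begin{itemize}
\item The degrees of the rational curves on $X$ are bounded (Voisin \cite[Conjecture 3.9]{V2}).
\item More precisely, $R_m(X)$ has dimension $n-4-\kappa m$, and is empty when this number is negative (see Riedl--Yang \cite[Conjecture 1.1]{RY}).
\item The positive-dimensional subvarieties of $X$ that are not of general type lie in a proper closed subset (Lang \cite{La}). One also expects $X$ to be algebraically hyperbolic outside such a subset.
\end{itemize}

\paragraph{Previous results.}
Building on Clemens \cite{Cl} and Ein \cite{Ein}, Voisin \cite{V1} showed that $X$ has no rational curves if $d\ge2n-2$ and $n\ge4$. Pacienza \cite{Pa} treated $d=2n-3$. Using a theorem of Clemens and Ran \cite{ClR}, Riedl and Yang \cite{RY} proved that all rational curves are lines if $d\ge(3n+1)/2$. Coskun and Riedl \cite{CR2} extended this to $d\ge3n/2$, and proved algebraic hyperbolicity outside the union of the lines for $d\ge(3n+2)/2$. Abe \cite{Abe} refined the Clemens--Ran theorem for subvarieties of geometric genus zero. Bastianelli and Pacienza \cite{BP} obtained analogues for complete intersections. Very general quintic surfaces \cite{CR1} and sextic threefolds \cite{LZ} are algebraically hyperbolic. To our knowledge, all earlier cases of the three conjectures require $d/n$ to stay bounded away from $1$ as $n$ grows.

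\paragraph{New results.}
We assume
\begin{equation}\tag{$*$}
d\ge n+3,\qquad\text{or}\qquad d=n+2\ \text{ and }\ n\ge1000 .
\end{equation}
``Very general'' will mean that the coefficients of the equation of $X$ are algebraically independent over $\QQ$. A rational normal curve of degree $m$ is a smooth rational curve of degree $m$ spanning a $\PP^m$.

\begin{mainthm}\label{A}
Assume $(*)$. Every rational curve on $X$ is a rational normal curve of degree $m\le(n-4)/\kappa$. For every such $m\ge1$, the space $R_m(X)$ is nonempty and smooth of dimension $n-4-\kappa m$. There is no curve of geometric genus one on $X$.
\end{mainthm}

\begin{mainthm}\label{B}
Assume $(*)$. The union $Z$ of the rational curves on $X$ is closed, and is empty or of dimension at most $2n-2-d$. Let $f:Y\to X$ be a resolution of a subvariety of dimension $r\ge1$ not contained in $Z$. Then
\[K_Y-\tfrac1{16dr}f^*\OO(1)\]
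is pseudoeffective. In particular $Y$ is of general type, and every integral curve $C\not\subset Z$ of geometric genus $g$ satisfies $2g-2\ge\deg C/(16d)$.
\end{mainthm}

So all three conjectures hold under $(*)$, and Lang's exceptional set is exactly $Z$. We do not treat the finitely many cases $d=n+2$, $n<1000$. The constant $1000$ has not been optimized.

\paragraph{Method.}
To a curve $C\to X$ and a hyperplane section $\Xi$ we attach functions $u_k(\lambda)$. They form a version of the Hilbert function of $\Xi$ in which the equations may vary along $C$, with slope bounded by $\lambda$. Differentiating the equations of $\Xi$ as $X$ deforms shows that $u_k$ grows slowly with $k$ when $C$ has small genus (Section \ref{s:ineq}). Slow growth produces a family of curves of low degree in $X$ through the points of $C$ (Section \ref{s:hilb}), and these are rational normal curves (Section \ref{s:low}).

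The starting point is the variational method of \cite{Cl,Ein,V1}. The families of curves generalize the lines and scrolls of \cite{V1,ClR,CR1}. In Proposition \ref{flat}, Step 1 is a form of the regularity criterion of Bayer and Stillman \cite{BS}, proved by the familiar device of commuting multiplication operators. Step 3 is in the spirit of the lifting theorems of Laudal \cite{Lau} and Chiantini--Ciliberto \cite{CC}.

\section{Generic hyperplanes and derivations}

Let $S=\CC[x_0,\dots,x_n]$ and let $F\in S_d$ define $X$. Until Section \ref{s:num} we assume only $d\ge n+2$. Twists $\OO(k)$ are always pulled back from $\PP^n$.

A linear form $H$ is \emph{generic} for given data if its coefficients are algebraically independent over a countable algebraically closed field $k_0$ over which $F$ and the data are defined. We also write $H$ for the hyperplane, and put $\GG=\operatorname{Aut}(\CC/k_0(H))$. If $W$ is an irreducible $k_0$-variety mapping to $\PP^n$, then $\GG$ permutes the components of the preimage of $H$ transitively, because the incidence variety is irreducible. We identify $S/(H)$ with $R=\CC[x_1,\dots,x_n]$.

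We describe deformations of $X$ by derivations of $\CC$, acting on polynomials coefficientwise. By algebraic independence there are $\partial_G\in\operatorname{Der}_\QQ(\CC)$, linear in $G\in S_d$, with $\partial_GF=G$ and $\partial_GH=0$. For a smooth complex variety $Y$, let $\TT_Y$ be the sheaf of $\QQ$-derivations of $\OO_Y$ whose restriction to $\CC$ is an $\OO_Y$-linear combination of the $\partial_G$. By smoothness there is an exact sequence
\[0\to T_Y\to\TT_Y\xrightarrow{\ \xi\mapsto\xi F\ }S_d\otimes\OO_Y\to0 .\]
Let $f:Y\to X$ be a morphism, given locally by homogeneous coordinates $x$. Then $\xi\mapsto\xi x \bmod x$ extends the differential to $df:\TT_Y\to f^*T_{\PP^n}$. Differentiating $F(x)=0$ gives
\begin{equation}\label{dF}
(\xi F)(x)+dF(\xi x)=0 .
\end{equation}
Suppose a local section $P$ of $R_k\otimes\OO_Y$ satisfies $P(x)=Q\cdot H(x)$ with $Q\in\OO_Y$. Then along $f^{-1}(H)$ we have
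\begin{equation}\label{dP}
(\xi P)(x)+\theta_P(\xi x)=0,\qquad \theta_P:=dP-Q\,dH .
\end{equation}
Here $dP$ is the differential in the variables $x_i$. By Euler's formula, $\theta_P$ is a cotangent vector to $\PP^n$.

\section{Curves of low degree}\label{s:low}

\begin{lemma}\label{low}
Let $\Gamma\subset X$ be an integral curve of degree $m$. Assume one of the following:
\begin{enumerate}
\item[(i)] $m\le n-1$;
\item[(ii)] $m<\binom n2$, and a generic hyperplane section of $\Gamma$ imposes independent conditions on forms of some degree $l\ge1$ with $3l\le n+1$.
\end{enumerate}
Then $\Gamma$ is a rational normal curve and $\kappa m\le n-4$.
\end{lemma}

\begin{proof}
Let $f:C\to\Gamma$ be the normalization, $g$ its genus, and $s$ the dimension of the span of $\Gamma$. Let $r_k$ be the Hilbert function of a generic section $\Xi=\Gamma\cap H$. Put $t_k=m-r_k$ and $\pi=\sum_{k\ge1}t_k$. By Castelnuovo theory \cite[III.2]{ACGH}, we have $r_1=s$, $r_k\ge\min(m,r_{k-1}+1)$ and $g\le\pi$, and the image of $S_d$ in $H^0(\OO_C(d))$ has dimension at least $dm+1-\pi$.

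Let $N$ be the quotient of $f^*T_{\PP^n}$ by the saturation of $T_C$. The map $df$ induces $\sigma:S_d\to H^0(N)$. By \eqref{dF}, its image $W$ has dimension at least $dm+1-\pi$.

Choose a flag $R_1=V_n\supset\dots\supset V_2$ over $\QQ$, with $\dim V_j=j$, as follows. Given $V_j$ with $j\ge3$, let $P_j\in\Sym V_j$ be a nonzero form of least degree vanishing on $\Xi$, defined over $k_0(H)$. Take a general rational $v_j\in V_j^*$ and put $V_{j-1}=\ker v_j$. By minimality and the transitivity of $\GG$, the derivative $\partial_{v_j}P_j$ vanishes nowhere on $\Xi$.

Let $\Lambda_j\subset H$ be the zero locus of $V_j$. By generality $\Lambda_2$ misses the tangent lines of $C$. So the constant vector fields in the directions of $\Lambda_j$ span subbundles $0=N_n\subset\dots\subset N_2\subset N$. They satisfy $N_{j-1}/N_j=\OO_C(1)$ and $N/N_2\subset K_C(3)$. Let $W_j$ be the image of $W\cap H^0(N_{j-1})$ in $H^0(\OO_C(1))$, and put $b_j=m+1-\dim W_j$. Since $h^0(K_C(3))=3m+g-1$, the lower bound for $\dim W$ gives
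\begin{equation}\label{count}
\kappa m+\sum_{j=3}^nb_j\le n-4+g+\pi .
\end{equation}

We have two bounds for $b_j$:
\begin{equation}\label{bj}
b_j\ge\min(g,m/2),\qquad\text{and}\qquad b_j\ge t_k\ \text{ whenever }\ \tbinom{k+j-1}k>r_k .
\end{equation}
The first follows from Riemann--Roch and Clifford's theorem. In the second case $\deg P_j\le k$. If $\varphi\in W_j$ comes from $\sigma(G)$, then \eqref{dP} gives $\varphi\,\partial_{v_j}P_j=-\partial_GP_j$ on $\Xi$. So $W_j|_\Xi$ has dimension at most $r_k$, and $\dim W_j\le r_k+1$.

Assume (i), and put $w=t_1=m-s$. Then $g+\pi\le w(w+1)$. If $w\ge1$, then $s\ge2$, and $b_j\ge w$ for $j>s$. So \eqref{count} gives $m+(n-m-1)w\le n-4$. This is impossible, as the left side is at least $n-1$. Hence $w=0$, so $\Gamma$ is a rational normal curve, and \eqref{count} gives $\kappa m\le n-4$.

Now assume (ii) and $m\ge n$. If $l=1$, then $\pi=0$, contradicting \eqref{count}. So $l\ge2$. We have $t_k=0$ for $k\ge l$, and $b_{n+1-k}\ge t_k$ for $2\le k<l$. There are $n-1-l\ge2(l-1)$ indices $3\le j\le n+1-l$, and $g\le(l-1)m$. So the $b_j$ with these indices sum to at least $g$. Now \eqref{count} gives $m+b_n\le n-4+t_1$. If $s<n$ then $b_n\ge t_1$, and if $s=n$ then $t_1=m-n$. Both cases are contradictory.
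\end{proof}

From now on, $Z$ denotes the union of the integral curves of degree at most $n-1$ on $X$. It is closed because Chow varieties are proper. Theorem \ref{A} will identify it with the union of all the rational curves.

\section{A Hilbert function with slopes}\label{s:hilb}

Let $C$ be a smooth projective curve, $K=\CC(C)$, and $f:C\to X$ a morphism with $e=\deg\OO_C(1)>0$. Write $\ndeg=\deg/e$. On a finite cover of $C$ we also divide by the degree of the cover. Slopes are computed with $\ndeg$.

For a vector bundle $E$ and $\lambda\ge0$, define
\[u(E,\lambda)=\min_{J\subset E}\bigl(-\ndeg J+\lambda\rk(E/J)\bigr)=\sum_i\min(\mu_i,\lambda).\]
Here the $-\mu_i$ are the Harder--Narasimhan slopes of $E$, repeated according to rank. The minimum is attained by the part of the Harder--Narasimhan filtration with slopes $\ge-\lambda$. The function $u$ is unchanged by finite pullback. For an exact sequence of bundles $0\to E'\to E\to E''\to0$, intersecting and projecting $J$ gives
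\begin{equation}\label{super}
u(E,\lambda)\ge u(E',\lambda)+u(E'',\lambda).
\end{equation}

Let $H$ be generic for $f$. Then $\Xi=f^{-1}(H)$ consists of $e$ distinct points, each generic over $k_0$. Put
\[E_k=\ker\bigl(R_k\otimes\OO_C\to\OO_\Xi(k)\bigr),\qquad u_k(\lambda)=u(E_k,\lambda),\qquad c_k(\lambda)=1-u_k(\lambda).\]
The numbers $\mu_i$ of $E_k$ are nonnegative and sum to $1$. Hence $c_k(\lambda)=\sum_i(\mu_i-\lambda)_+$, where $a_+=\max(a,0)$.

Let $J_k\subset E_k$ be the part of the filtration with slopes $\ge-\lambda$, and put
\[B_k=(R_k\otimes\OO_C)/J_k,\qquad\rho_k=\rk B_k,\qquad\beta_k=\ndeg B_k\ge0 .\]
These depend on $\lambda$. We have $u_k=\beta_k+\lambda\rho_k$, and the right derivative of $u_k$ is $\rho_k$. By slopes, $R_1J_k\subset J_{k+1}$, so $\bigoplus B_k$ is a graded algebra. Fix a coordinate $z\in\{x_1,\dots,x_n\}$ that is not identically zero on $C$. It vanishes nowhere on $\Xi$.

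\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $u_k<1$, then $B_k$ is locally free and $\rho_k\ge1$.
\item[(b)] Let $Q_k=B_k/zB_{k-1}$. Then $u_k-u_{k-1}\ge\lambda\rk Q_k+\ndeg Q_k$, and $\ndeg Q_k\ge0$.
\item[(c)] If $Q_l$ is torsion, then so is $Q_k$ for all $k\ge l$, and $\rho_{l-1}\ge\rho_l\ge\rho_{l+1}\ge\cdots$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The torsion of $B_k$ embeds in $\OO_\Xi(k)$, and its support is $\GG$-invariant. If it is nonzero it has length $e$, and then $\beta_k\ge1$ because $B_k$ is globally generated. Also $B_k\neq0$, since it surjects onto $\OO_\Xi(k)$.

(b) Intersect and project $J_k$ in the exact sequence $0\to E_{k-1}\xrightarrow{z}E_k\to(R/z)_k\otimes\OO_C\to0$. The quotient of the last term by the image of $J_k$ is $Q_k$.

(c) The algebra $\bigoplus Q_k$ is generated in degree one.
\end{proof}

Let $\Theta\subset C\times H$ be a reduced curve all of whose components dominate $C$. General $y_1,y_2\in R_1$ define a morphism $\Theta\to C\times\PP^1$ that is birational onto its image. If $m=\deg(\Theta/C)$ and $h=\deg\OO_\Theta(1)$, the image is cut out by a section of $\mathcal L\boxtimes\OO(m)$ with $\deg\mathcal L=h$. We call this section a \emph{projected equation} of $\Theta$.

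\begin{lemma}\label{det}
Let $B,B'$ be quotient bundles of $R_l\otimes\OO_C$ and $R_{l+1}\otimes\OO_C$. Suppose that multiplication by each $y\in R_1$ induces a map $[y]:B\to B'$, which is generically an isomorphism for general $y$. If the forms in the kernel of $R_{l+1}\otimes\OO_C\to B'$ vanish on $\Theta$, then $h\le\deg B'-\deg B$.
\end{lemma}

\begin{proof}
The determinant $\det(y_2[y_1]-y_1[y_2])$ is a nonzero section of $(\det B'\otimes\det B^{-1})\boxtimes\OO(\rk B)$ on $C\times\PP^1$. Evaluation at a point of $\Theta$ is a nonzero functional on the fibre of $B'$, and it kills the image of the corresponding matrix. So the determinant is divisible by the projected equation.
\end{proof}

Call $f$ \emph{exceptional} if the point $f\in X(K)$ lies on a rational normal curve $\Gamma\subset X_K$ of degree at most $n-1$, defined over $K$. In that case $f(C)\subset Z$.

\begin{prop}\label{flat}
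Let $l\ge1$ and $\lambda>0$. Suppose that $u_{l+1}<1$, that $Q_l$ is torsion, that $\rho_l=\rho_{l+1}=:\rho$, and that
\[\Delta:=u_{l+1}-u_l<\min(\lambda/2,\,1/d).\]
Suppose also that $\rho\le n-1$, or that $\rho<\binom n2$ and $3l\le n+1$. Then $f$ is exceptional.
\end{prop}

\begin{proof}
We regard $\Xi$ as a subset of the graph of $f$ in $C\times\PP^n$. Note that
\begin{equation}\label{small}
(2\rho+1)\Delta<\lambda\rho+\Delta\le u_{l+1}<1 .
\end{equation}

\emph{Step 1: a curve through $\Xi$.}
By Lemma \ref{basic}, $Q_l$ and $Q_{l+1}$ are torsion sheaves of total length at most $e(u_{l+1}-u_{l-1})<e$. So both vanish at some $p\in\Xi$. Over $\OO_{C,p}$, the map $z:B_l\to B_{l+1}$ is then an isomorphism of free modules.

For $y\in R_1$, let $T_y=z^{-1}y$, an endomorphism of $B_l$. Every element of $B_l$ has the form $zb$ with $b\in B_{l-1}$. We have $T_y(zb)=yb$ and $T_{y'}T_y(zb)=z^{-1}y'yb$. So the $T_y$ commute, and $P(T)z^l=P$ for $P\in R_l$. Thus $B_l$ is a cyclic module over $\OO_{C,p}\otimes R/(z-1)$, and so is a quotient algebra of it.

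This algebra defines a subscheme of $\operatorname{Spec}\OO_{C,p}\times H$ that is finite and flat of degree $\rho$ and imposes independent conditions on $R_l$. The functional $P\mapsto(P/z^l)(f(p))$ is an algebra homomorphism, so the subscheme contains $(p,f(p))$. Its generic fibre does not depend on $p$ and is $\GG$-invariant. Hence the closure $\widehat\Theta\subset C\times H$ of this generic fibre contains all of $\Xi$.

\emph{Step 2: the curve lies in $C\times X$.}
Let $\Theta_1$ be a reduced component of $\widehat\Theta$ that meets $\Xi$, say in $e_1$ points. Let $\Theta$ be the union of its $\GG$-conjugates. Then $\Theta\supset\Xi$, and there are at least $e/e_1$ conjugates. Lemma \ref{det} gives $h:=\deg\OO_\Theta(1)\le e\Delta$. Hence
\[h_1:=\deg\OO_{\Theta_1}(1)\le e_1\Delta,\qquad m_1:=\deg(\Theta_1/C)\le\rho .\]
Since $dh_1<e_1$ and $F$ vanishes on $\Xi$, it vanishes on $\Theta_1$.

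\emph{Step 3: as $H$ varies, these curves sweep out a surface.}
Let $\iota:D\to C\times\PP^n$ be the normalization of $\Theta_1$. Choose points $p_1,\dots,p_{e_1}\in D$ over the points of $\Theta_1\cap\Xi$. These data are defined over a finite extension of $k_0(H)$. Spread them out to a smooth family of pointed curves over a $k_0$-variety \'etale over the space of linear forms. Moving $H$ in the direction $L\in S_1$ gives a section $\nu_L$ of $\mathcal N=\iota^*T_{C\times\PP^n}/T_D$, with $dH(\nu_L)=-L$. Put
\[\omega=L\nu_{L'}-L'\nu_L\in H^0(\mathcal N(1)),\qquad\text{so that }dH(\omega)=0 .\]

The point $\iota(p_i)$ moves along the graph of $f$, which is transverse to $H$. Its velocity is therefore a fixed vector times the value of $L$ at that point. So $\omega(p_i)=0$.

Let $P$ be a projected equation of $\Theta_1$, viewed on $C\times\PP^n$. Then $dP(\omega)$ is a section of a line bundle of degree $(2m_1+1)h_1$ on $D$, and it vanishes at every $p_i$. This degree is less than $e_1$ by \eqref{small}, so $dP(\omega)=0$. At a general point of $D$, the covector $dH$ and the various $dP$ span the dual of $\mathcal N$. So $\omega$ vanishes generically, for all $L$ and $L'$.

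Thus the $\nu_L$ span at most a line in the generic fibre of $\mathcal N$. The map from the total space of the family to $C\times\PP^n$ therefore has rank at most $2$. The closure of its image is an irreducible surface $\Sigma\subset C\times X$. It is defined over $k_0$ and contains the graph of $f$.

\emph{Step 4: the fibres of $\Sigma$.}
By Bertini's theorem and the transitivity of $\GG$, the cycle $\Sigma\cdot H$ equals $\Theta$. Take $t\in C$ generic over $k_0(H)$. Then $H$ is generic for the fibre $\Sigma_t$, and $\Sigma_t\cap H\subset\widehat\Theta_t$. By Lemma \ref{low}, every component of $\Sigma_t$ is a rational normal curve of degree at most $n-4$. So the same holds for the geometric generic fibre of $\Sigma\to C$.

A general partial derivative of a projected equation of $\Theta$, taken in the variables $y_1,y_2$, vanishes on no component of $\Theta$. It has at most $(2\rho-1)h<e$ zeros on $\Theta$. Hence $\Theta\to C$ is \'etale at some $p\in\Xi$. The cycle $\Sigma_p$ then meets $H$ with multiplicity one at $f(p)$, so only one of its components contains $f(p)$. As $p$ is generic over $k_0$, the point $f$ lies on a unique component of the geometric generic fibre. That component is defined over $K$.
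\end{proof}

\section{The main inequality}\label{s:ineq}

\begin{prop}\label{main}
Let $Y$ be a normal projective variety of dimension $r\ge1$ with an ample divisor $A$. Let $f:Y\dashrightarrow X$ be generically finite onto its image. Fix integers $k_2,\dots,k_n\ge1$ and put $N_j=\binom{k_j+j-1}{k_j}$.

Let $C$ be a generic complete intersection curve of divisors in $|aA|$, with $a$ large and divisible ($C=Y$ if $r=1$). Let $u_k,c_k$ be the functions attached to $f|_C$ and a generic $H$, and put $\delta=K_Y\cdot C/e$. Then there are $\gamma_j\ge0$ with $N_j\gamma_j\le u_{k_j}(\gamma_j)$ such that, for all $\lambda\ge0$,
\begin{equation}\label{ineq}
\delta\ \ge\ \kappa-(n-2)\lambda+\sum_{j=2}^nc_{k_j}(\lambda+\gamma_j)-\sum_{k=1}^dc_k(\lambda).
\end{equation}
\end{prop}

\begin{proof}
We work on the open set where $Y$ is smooth and $f$ is defined. Its complement has codimension at least two, so it contains $C$. We first choose $H$ generic for $(Y,f,A)$, and then $C$ generic over $k_0(H)$. By symmetry of algebraic independence, $H$ is then generic for $f|_C$. Slopes on $Y$ are taken with respect to $A$, normalized so that $\OO_Y(1)$ has slope $1$.

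\emph{Step 1: equations with independent differentials.}
Let $D=f^{-1}(H)$. We construct a flag $R_1=V_n\supset\dots\supset V_1$ over $\QQ$, with $\dim V_j=j$. Given $V_j$ with $j\ge2$, put
\[\mathcal E_{j,l}=\ker\bigl(\Sym^lV_j\otimes\OO_Y\to\OO_D(l)\bigr),\qquad\gamma_j=-\mu_{\max}(\mathcal E_{j,k_j}).\]
Then $0\le\gamma_j\le1/N_j<1$. Let $l_j\le k_j$ be the least integer with $\mu_{\max}(\mathcal E_{j,l_j})\ge-\gamma_j$. Since $\mathcal E_{j,0}=\OO_Y(-D)$, we have $l_j\ge1$. Let $\mathcal P_j$ be the maximal destabilizing subsheaf of $\mathcal E_{j,l_j}$.

Choose a rational $v_j\in V_j^*$ with $\partial_{v_j}\mathcal P_j\ne0$, and put $V_{j-1}=\ker v_j$. The sheaf $\partial_{v_j}\mathcal P_j$ has slope at least $-\gamma_j$, so it is not contained in $\mathcal E_{j,l_j-1}$. Thus $P\mapsto(\partial_{v_j}P)(x)$ is a nonzero map $\mathcal P_j\to\OO_D(l_j-1)$. By transitivity of $\GG$ it is nonzero on every component of $D$. So it is nonzero at every point of $\Xi=C\cap D$.

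Flenner's theorem \cite{Fl} says that a semistable torsion-free sheaf on a normal projective complex variety remains semistable on a general complete intersection curve of large degree. So $\mathcal P_j|_C$ is semistable of slope $\ge-\gamma_j$, and all slopes of $\mathcal E_{j,k_j}|_C$ are $\le-\gamma_j$. The latter bundle has rank $N_j$, and the quotient of $E_{k_j}$ by it embeds in a trivial bundle. Hence \eqref{super} gives $u_{k_j}(\gamma_j)\ge N_j\gamma_j$.

\emph{Step 2: reduction to line bundles.}
Fix $\eta>0$. There are a finite cover $\psi:C'\to C$, \'etale over $\Xi$, and line subbundles $L_j\subset\psi^*\mathcal P_j$ with two properties: $0\ge\ndeg L_j\ge-\gamma_j-\eta$, and $(\partial_{v_j}P_j)(x)\neq0$ at every point over $\Xi$, for a local generator $P_j$ of $L_j$.

Indeed, let $\mathcal P$ be semistable of rank $b$ and unnormalized slope $\mu$. On the bundle of lines in $\mathcal P$, the class $\OO(1)+(\mu+\eta')[\text{fibre}]$ is ample for every rational $\eta'>0$ \cite[\S6.4]{Laz}. A general complete intersection curve of high multiples of this class is \'etale over $\Xi$, and it avoids a given hyperplane in each fibre over $\Xi$. On it the tautological line bundle has degree $\mu-(b-1)\eta'$ times the degree of the cover. Apply this to each $\mathcal P_j|_C$ and pass to a common cover.

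\emph{Step 3: differentiating the equations.}
The map
\[\TT_Y\otimes\mathcal P_j\to(R_{l_j}\otimes\OO_Y)/\mathcal P_j,\qquad\xi\otimes P\mapsto\xi P,\]
is $\OO_Y$-linear. Let $B^{(j)}$ be the sheaf $B_{l_j}$ on $C$ for the parameter $\lambda+\gamma_j$. By its slope, $\mathcal P_j|_C$ maps to zero in $B^{(j)}$. We obtain a map
\[\psi^*(\TT_Y|_C)\longrightarrow\bigoplus_{j=2}^n\psi^*B^{(j)}\otimes L_j^{-1}.\]
Let $\TT'$ be its kernel. Every quotient of the target has nonnegative degree, and $\ndeg\TT_Y|_C=-\delta$. So $\TT'$ has corank at most $\sum_j\rk B^{(j)}$, and
\[-\ndeg\TT'\le\delta+\sum_j\bigl(\ndeg B^{(j)}+(\gamma_j+\eta)\rk B^{(j)}\bigr).\]

At a point over $\Xi$, every $\xi\in\TT'$ satisfies $(\xi P_j)(x)=0$. By \eqref{dP}, $df(\xi)$ is then killed by $\theta_{P_2},\dots,\theta_{P_n}$. These $n-1$ covectors are independent, since $\theta_{P_j}$ lies in $V_j\setminus V_{j-1}$ modulo $H$. So $df|_{\TT'}$ has rank at most one at every point over $\Xi$.

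Let $i$ be the rank of the image sheaf $df(\TT')$. As $T_{\PP^n}(-1)$ is globally generated of degree one, the saturation of this image has normalized degree at most $i+1$. The image has colength at least $i-1$ in its saturation at each point over $\Xi$. Therefore $\ndeg df(\TT')\le2$.

\emph{Step 4: comparison.}
Let $M_k=\ker(S_k\otimes\OO_C\to\OO_C(k))$ and $\KK=\ker(df|_{\TT'})$. By \eqref{dF}, the map $\xi\mapsto\xi F$ sends $\KK$ into $\psi^*M_d$. It is injective because $f$ is generically finite. We have $\ndeg\KK\ge\ndeg\TT'-2$. Since $\rk\TT_Y=\rk M_d+1+r$, the corank of $\KK$ in $\psi^*M_d$ is at most $n-2+\sum_j\rk B^{(j)}$.

Use $\KK$ in the definition of $u$, let $\eta\to0$, and recall that $u_{l_j}\le u_{k_j}$. This gives
\[u(M_d,\lambda)\le\delta+2+(n-2)\lambda+\sum_{j=2}^nu_{k_j}(\lambda+\gamma_j).\]
On the other hand, the exact sequences $0\to M_{k-1}\xrightarrow{H}M_k\to E_k\to0$ and \eqref{super} give $u(M_d,\lambda)\ge\sum_{k=1}^du_k(\lambda)$. Substituting $u_k=1-c_k$ yields \eqref{ineq}.
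\end{proof}

Call $\ell_j=c_{k_j}(\lambda)-c_{k_j}(\lambda+\gamma_j)$ the \emph{loss} of the index $j$. For $\lambda>0$, $\rho=\rho_{k_j}$ and $\beta=\beta_{k_j}$, we have
\begin{equation}\label{loss}
\gamma_j\le\frac1{N_j},\qquad(N_j-\rho)\ell_j\le\rho\beta,\qquad\ell_j\le\frac{\rho(1-\lambda\rho)}{N_j}\le\frac1{4\lambda N_j}.
\end{equation}
The first inequality is clear. For the second, $u_{k_j}(t)\le\beta+\rho t$ for all $t\ge0$, so $0\le\ell_j\le\rho\gamma_j$ and $(N_j-\rho)\gamma_j\le\beta$. The third follows from the second and $\beta+\lambda\rho+\ell_j\le1$.

\section{The numerical argument}\label{s:num}

\begin{prop}\label{num}
Assume $(*)$. In Proposition \ref{main} one can choose the $k_j$ so that either $f|_C$ is exceptional or $\delta\ge1/(16d)$.
\end{prop}

We assume that $f|_C$ is not exceptional. If $d\ge2n$, then \eqref{ineq} with $\lambda=1$ gives $\delta\ge d-2n+1\ge1$. So assume $d\le2n-1$.

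\subsection*{The case $d\ge n+3$}

Here $n\ge4$. We first show that for $1/n\le\lambda\le2/d$ and $k\ge1$,
\begin{equation}\label{growth}
u_k\ge\min\Bigl(1,\ \frac{u_1+(k-1)\lambda}2\Bigr).
\end{equation}
Suppose $u_k<1$. If none of $Q_1,\dots,Q_k$ is torsion, then $u_k\ge u_1+(k-1)\lambda$ by Lemma \ref{basic}. Otherwise let $Q_i$ be the first torsion one. Then $u_i\ge u_1+(i-2)\lambda$, and
\[n>u_i/\lambda\ge\rho_i\ge\dots\ge\rho_k\ge1 .\]
So $\rho_l=\rho_{l+1}$ for at least $k-i+1-u_i/\lambda$ indices $l$ with $i\le l<k$. For each of these, Proposition \ref{flat} forces $u_{l+1}-u_l\ge\lambda/2$. Hence $u_k\ge u_i/2+(k-i+1)\lambda/2$, which gives \eqref{growth}.

Take $k_2=1$, and $k_j=n+1-j$ for $j\ge3$. Thus $N_2=2$, and $N_j=\binom n{k_j}$ for $j\ge3$. By \eqref{ineq} and \eqref{loss},
\begin{equation}\label{work}
\delta\ge\kappa-(n-2)\lambda-\ell_n-\frac{\sigma_n}{4\lambda}-\sum_{k=n-1}^dc_k(\lambda)+c_1(\lambda+\gamma_2),\qquad\sigma_n:=\sum_{k=2}^{n-2}\binom nk^{-1}.
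\end{equation}
We have $\sigma_n\le15.5/(n+3)^2$. Indeed $\sigma_4=1/6$, and for $n\ge5$ we have $\sigma_n\le2/\binom n2+(n-5)/\binom n3$. The claim then reduces to $11n^3-137n^2+338n+684\ge0$, which holds for all integers $n\ge5$.

\emph{Suppose $\kappa\ge3$.} Take $\lambda=2/d$. Since $u_1\ge u_0=\lambda$, \eqref{growth} gives $c_k\le(d-k)/d$ for $k\le d$. So the sum in \eqref{work} is at most $(\kappa+2)(\kappa+3)/(2d)$. Using $2\kappa+3\le d<2n$, we get
\[\delta\ge(\kappa-2)\Bigl(1-\frac{\kappa+3}{2d}\Bigr)-\frac d{8n}-\frac{d\sigma_n}8\ge\frac23-\frac14-\frac13=\frac1{12}.\]

\emph{Suppose $\kappa=2$.} Write $u_1(2/d)=2w/d$, so $w\ge1$. At $\lambda=2/d$, \eqref{growth} and \eqref{work} give
\begin{equation}\label{two}
d\delta\ge10-d\ell_n-\tfrac{31}{16}-T(w)+d\,c_1(\lambda+\gamma_2),\qquad T(w):=\sum_{i=1}^5(i-w)_+ .
\end{equation}

If $w<2$, then $\rho_1=1$, $d\beta_1=2(w-1)$ and $T(w)=14-4w$. By \eqref{loss}, $\ell_n\le\beta_1/(n-1)$ and $\ell_2\le\beta_1$. So the last term of \eqref{two} is at least $d-4w+2$, and $d\delta\ge d-2-\frac{31}{16}-\frac2{n-1}>1$.

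If $2\le w\le5$, then $T(w)\le8-w$. By \eqref{loss}, $d\ell_n\le\rho_1(d-2\rho_1)/n\le\max(2,\rho_1)\le w$. So $d\delta\ge1/16$.

If $w>5$, by continuity there is $\lambda\in(1/n,2/d)$ with $u+(n-2)\lambda=2$, where $u=u_1(\lambda)$. We use this $\lambda$ in \eqref{work}. Then $u>10/d$, and $c_k(\lambda)=0$ for $k\ge n-1$ by \eqref{growth}. Put $y=\lambda\rho_1$, so $y\le u\le1$. By \eqref{loss},
\[\ell_n\le\frac{y(1-y)}{n\lambda}\le\frac{u-u^2/2}{2-u}=\frac u2 .\]
Hence $\delta\ge u/2-n\sigma_n/4>5/d-4/d=1/d$.

\subsection*{The case $d=n+2$, $n\ge1000$}

Put $\lambda_0=1/(4n)$ and $\eta=1/(8n)$. We first show that
\begin{equation}\label{decay}
c_{l-1}(\lambda_0)\ge(1+\eta)\,c_{l+1}(\lambda_0)\qquad\text{for }1\le l\le(n+1)/3 .
\end{equation}
Otherwise the function $(1+\eta)c_{l+1}-c_{l-1}$ has a positive maximum on $[\lambda_0,1]$, at some $\lambda<1$. At this $\lambda$ we have $u_{l+1}<1$ and $u_{l+1}-u_{l-1}<\eta\le\min(\lambda/2,1/d)$. By Lemma \ref{basic}, $Q_l$ is torsion and $4n>\rho_{l-1}\ge\rho_l\ge\rho_{l+1}$. The right derivative at the maximum is nonpositive, so $\rho_{l-1}\le(1+\eta)\rho_{l+1}<\rho_{l+1}+1$. The three ranks are therefore equal. By Proposition \ref{flat}, $f|_C$ is exceptional, a contradiction.

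Let $q=\lfloor n/50\rfloor\ge20$, and choose
\[k_j=\begin{cases}n+1-j&\text{if }j\le q\text{ or }j>n-q,\\ 2&\text{if }n-q-6\le j\le n-q,\\ q&\text{for the remaining }n-2q-7\text{ indices.}\end{cases}\]
Suppose, for a contradiction, that $\delta<1/(6n)$.

For $0<\lambda\le1/(2n)$, \eqref{loss} and $\rho_1\le n$ give $\ell_n\le1-n\lambda$. So $1-(n-2)\lambda-\ell_n\ge2\lambda$. If $c_2(1/(2n))=0$, then \eqref{ineq} gives $\delta\ge1/n$. Hence $E_2$ has some $\mu_i>1/(2n)$, and $c_2(\lambda_0+\gamma)\ge1/(4n)-\gamma$ for all $\gamma\ge0$.

Now use \eqref{ineq} at $\lambda=\lambda_0$, where $\ell_j\le n/N_j$. Discard the nonnegative terms with $j=2,3$. The other indices contribute as follows.
\begin{itemize}
\item The index $j=n$ cancels $c_1$, and $1-(n-2)\lambda_0-\ell_n\ge0.5/n$.
\item The other indices with $k_j=n+1-j$ cancel the terms $c_k$ with $2\le k\le q$ or $n-q<k\le n-3$. Their total loss is at most $n/\binom n2+2n/\binom n3+n^2/\binom n4\le2.04/n$.
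\item The seven indices $n-q-6\le j\le n-q$ have $N_j\ge n^2/3$. They contribute at least $7/(4n)-21/n^2\ge1.729/n$.
\item The remaining indices contribute $(n-2q-7)c_q$, less a total loss of at most $n^2/\binom{2q}q\le0.01/n$. Here we use $\binom{2q}q\ge100\,(50(q+1))^3$ for $q\ge20$.
\end{itemize}
Since $0.5-2.04+1.729-0.01>1/6$, we obtain
\[\sum_{k=q+1}^{n-q}c_k+\sum_{k=n-2}^{n+2}c_k>(n-2q-7)c_q .\]
As $c_k$ is nonincreasing in $k$, it follows that $c_q>0$ and
\begin{equation}\label{twelve}
\sum_{k=q+1}^{n-q}(1-c_k/c_q)<12 .
\end{equation}

Put $L=\lfloor(n+1)/3\rfloor+1$. Then $\lfloor(L-q)/2\rfloor\ge0.156n$. So \eqref{decay} gives $c_k\le c_q/1.0195$, and hence $1-c_k/c_q\ge0.019$, for all $k\ge L$. There are at least $0.646n\ge646$ integers in $[L,n-q]$. Since $646\cdot0.019>12$, this contradicts \eqref{twelve}. Proposition \ref{num} is proved.\qed

\section{Proofs of the theorems}

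For Theorem \ref{A} we need one more result. It extends to rational normal curves the theorem of Riedl and Yang \cite{RY} that the Fano scheme of lines of $X$ contains no rational curves. In this section degrees are not normalized.

\begin{prop}\label{rigid}
Let $C$ be a smooth projective curve of genus at most one, and $K=\CC(C)$. Every rational normal curve $\Gamma\subset X_K$ is defined over $\CC$.
\end{prop}

\begin{proof}
Suppose not. Let $m=\deg\Gamma$. Let $\Sigma\subset C\times X$ be the closure of $\Gamma$, and $\pi:\widetilde\Sigma\to C$ a resolution of it. Then $h:=\OO_\Sigma(1)^2>0$. Let $I_k\subset S_k\otimes\OO_C$ be the subbundle of forms vanishing on $\Gamma$, and $A_k$ the quotient.

\emph{The degrees of the $A_k$.}
Let $H$ be a general hyperplane defined over $\QQ$, and $\Theta=\Sigma\cap H$. For $k\ge1$, the torsion-free quotient of $A_k/HA_{k-1}$ has rank $m$. By Lemma \ref{det} and induction, its degree is at least $(k-1)h$. Hence
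\begin{equation}\label{Ad}
-\deg I_d=\deg A_d\ge\tfrac12d(d-1)h .
\end{equation}
The preimage $\widetilde\Theta\subset\widetilde\Sigma$ of $H$ is smooth and finite over $C$. Let $b$ be the degree of its ramification divisor, so that $\deg\pi_*\OO_{\widetilde\Theta}(k)=kh-b/2$. For $k\ge1$ the inclusions
\[A_k\subset\pi_*\OO_{\widetilde\Sigma}(k),\qquad\pi_*\OO_{\widetilde\Sigma}(k)/\pi_*\OO_{\widetilde\Sigma}(k-1)\subset\pi_*\OO_{\widetilde\Theta}(k)\]
have full rank. So $0\le\deg A_1\le h-b/2$ and $\deg A_2\le3h$. Thus $b\le2h$, and all slopes of $I_2$ are at least $-3h$. The same holds for $I_d$, because $I_2\otimes S_{d-2}\to I_d$ is generically surjective.

\emph{Derivations preserving $\Gamma$.}
Let $\KK\subset\TT_C$ be the subbundle of derivations that preserve the ideal of $\Gamma$. Generically it is the kernel of the map
\[\TT_C\otimes K\to H^0(N_{\Gamma/\PP^n}),\qquad\xi\mapsto(P\mapsto\xi P|_\Gamma).\]
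Over $\overline K$ we have $N_{\Gamma/\PP^n}=\OO_{\PP^1}(m+2)^{m-1}\oplus\OO_{\PP^1}(m)^{n-m}$, so the target has dimension $(n+1)(m+1)-4$. Since $\Gamma$ is not constant, $\KK\cap T_C=0$. So $\xi\mapsto\xi F$ embeds $\KK$ in $I_d$, with corank at most $n-5-\kappa m\le n-6$. With \eqref{Ad} this gives
\begin{equation}\label{upper}
\deg\KK\le-\tfrac12d(d-1)h+3(n-6)h .
\end{equation}

\emph{A lower bound for $\deg\KK$.}
The bundle $\TT_C$ is nef, because $C$ has genus at most one. Let $\Theta'$ be a component of $\widetilde\Theta$, with maps $\pi':\Theta'\to C$ and $y:\Theta'\to H$. Let $b'$ be the degree of its ramification divisor, and $h'=\deg y^*\OO(1)$.

The subsheaf $\TT_{\Theta'}\subset\pi'^*\TT_C$ has colength $b'$. Since $H$ is defined over $\QQ$, we have a map $dy:\TT_{\Theta'}\to y^*T_H$, and its image has degree at most $nh'$. So the quotient of $\pi'^*\TT_C$ by the saturation of $\ker dy$ is a nef bundle of degree at most $nh'+b'$.

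Now use three general rational hyperplanes. They meet $\Gamma$ transversally in $3m$ geometric points. A derivation kills the affine coordinates of one of these points exactly when its image in $H^0(N_{\Gamma/\PP^n})$ vanishes there. A section of $N_{\Gamma/\PP^n}$ with $3m$ zeros is zero. So on a common finite cover, $\TT_C/\KK$ embeds in the direct sum of the $3m$ corresponding nef bundles. Therefore
\[\deg\KK\ge-\deg(\TT_C/\KK)\ge-3(n+2)h .\]
With \eqref{upper} this gives $d(d-1)/2\le6n-12$. That is false for $d\ge n+2$, since $(n+2)(n+1)-12n+24=n^2-9n+26>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $f:C\to X$ be the normalization of a curve of geometric genus at most one. Then $\delta\le0$, so $f$ is exceptional by Proposition \ref{num}. By Proposition \ref{rigid} the corresponding curve $\Gamma$ is constant, so it equals $f(C)$. Thus $f(C)$ is a rational normal curve. By Lemma \ref{low}, its degree $m$ satisfies $\kappa m\le n-4$.

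Fix such an $m$. The pairs $(\Gamma,G)$, with $\Gamma$ a rational normal curve of degree $m$ and $G\in H^0(I_\Gamma(d))$, form a smooth irreducible variety of dimension $\dim S_d+n-4-\kappa m$. By generic smoothness, it remains to show that this variety dominates $S_d$. It suffices to find one pair for which $dG:H^0(N_{\Gamma/\PP^n})\to H^0(\OO_\Gamma(d))$ is surjective.

In the span $\Lambda$ of $\Gamma$, the quadrics through $\Gamma$ generate $N^*_{\Gamma/\Lambda}(2)=\OO_{\PP^1}(m-2)^{m-1}$. The kernel of this evaluation map is a subbundle of a trivial bundle. So its summands have degree at least $-(m-1)(m-2)\ge-(d-2)m$, and its twist by $\OO_\Gamma(d-2)$ has no $H^1$. Using also the linear equations of $\Lambda$, we see that every map $N_{\Gamma/\PP^n}\to\OO_\Gamma(d)$ has the form $dG$.

Write $N_{\Gamma/\PP^n}=\bigoplus\OO_{\PP^1}(a_i)$. Then $a_i\le dm$ and $\sum(a_i+1)\ge dm+1$. So we can cover $\{0,\dots,dm\}$ by intervals of $a_i+1$ consecutive integers. Multiplication by the corresponding monomials is surjective on global sections.
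\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A} and Lemma \ref{low}, the closed set $Z$ is the union of all rational curves on $X$. If it is nonempty, its dimension is at most $n-3-\kappa=2n-2-d$.

Put $\varepsilon=1/(16d)$ and $L=f^*\OO(1)$. Let $\tau$ be the infimum of the real numbers $t$ for which $K_Y+tL$ is big. Fix a rational $t>\max(\tau,0)$.

Since $L$ is big and base point free, $tL$ is $\QQ$-linearly equivalent to a klt boundary. By \cite[Theorem 1.2]{BCHM}, a projective klt pair with big log canonical class has a log canonical model. So there is a birational contraction $\phi:Y\dashrightarrow Y_0$ to a normal projective variety such that $A=K_{Y_0}+t\phi_*L$ is ample. Moreover, on a common resolution $W$, the pullback of $K_Y+tL$ is the sum of the pullback $A_W$ of $A$ and an effective divisor. Let $L_W$ be the pullback of $L$.

Apply Proposition \ref{num} to $Y_0\dashrightarrow X$ and a multiple of $A$. The generic curve $C$ does not map into $Z$, so it is not exceptional. Hence $K_{Y_0}\cdot A^{r-1}\ge\varepsilon\,\phi_*L\cdot A^{r-1}$, that is,
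\[A_W^r\ge(t+\varepsilon)\,A_W^{r-1}\cdot L_W .\]

Siu's criterion \cite[Theorem 2.2.15]{Laz} says that a difference $P-Q$ of nef $\QQ$-divisors is big if $P^r>rP^{r-1}\cdot Q$. So $A_W-sL_W$ is big for every rational $s$ with $0<s<(t+\varepsilon)/r$. Then $K_Y+(t-s)L$ is big as well, and therefore
\[\tau\le t-(t+\varepsilon)/r .\]
Let $t$ decrease to $\max(\tau,0)$. If $\tau\ge0$ we get a contradiction. So $\tau<0$, and the limit gives $\tau\le-\varepsilon/r$. Hence $K_Y-(\varepsilon/r)L$ is pseudoeffective.
\end{proof}

\end{document}
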